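\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmIntro}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\U}{\mathrm{U}}

\title{On Stable Fusions of Stable Theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that any family of stable theories with infinite models, in pairwise disjoint languages, has a stable common completion. No hypothesis on ranks or multiplicities is needed. The conclusion cannot be improved to superstability, even for two $\omega$-stable theories. The same method gives a set $A$ of natural numbers with $A-A=\Z$ for which $(\Z,+,0,A)$ is stable, and we show that no such expansion is superstable.
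\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Two structures of the same size can be placed on a common universe in many ways. If both are well behaved, one would like to do this so that the result is still well behaved. Pillay and Tsuboi \cite{PT} formulate this as the amalgamation problem for a class of structures. In terms of theories, a \emph{fusion} of complete theories in pairwise disjoint languages is a completion of their union, and the problem asks which classes of theories are closed under fusion.

The best known answer is due to Hrushovski \cite{Hr}: two strongly minimal theories with the definable multiplicity property have a strongly minimal fusion. Ziegler \cite{Zi} extended this to theories of finite Morley rank and equal Morley degree in which rank and degree are definable. Baudisch, Martin-Pizarro and Ziegler \cite{BMZ} fused strongly minimal theories over a common vector space over a finite field. Without a finite rank one can instead superimpose the structures generically. Tsuboi \cite{Ts} showed in this way that two simple theories which eliminate $\exists^\infty$ have a simple fusion, and Kruckman, Tran and Walsberg \cite{KTW1,KTW2} developed a general theory of such fusions. However, the generic superposition of two stable structures usually has the independence property, and the known criteria for its stability restrict algebraic closure severely.

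Here we treat the class of all stable theories. To our knowledge it was open whether any two of them have a stable fusion. Our main result is that they do.

\begin{thmIntro}\label{Main}
Let $(T_i)_{i\in J}$ be complete stable one-sorted theories with infinite models, in pairwise disjoint languages $L_i$. Then $\bigcup_{i\in J}T_i$ has a stable completion.

Moreover, suppose that $J$ and all the $L_i$ are countable, and let $M_i$ be a countable model of $T_i$. Then there is a stable structure whose reduct to $L_i$ is isomorphic to $M_i$ for every $i\in J$.
\end{thmIntro}

In particular there is a single stable theory which has every countable stable theory with infinite models among its reducts. Unlike the constructions of Hrushovski and Ziegler, ours gives no bound on ranks. In this generality the loss cannot be avoided:

\begin{thmIntro}\label{NoSuper}
There are two $\omega$-stable theories, one of them strongly minimal, which have no superstable fusion.
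\end{thmIntro}

The method comes from the work of Palac\'in and Sklinos \cite{PS} on expansions of $(\Z,+,0)$; see also Poizat \cite{Po}. They name a very sparse set, such as the factorials. By a theorem of Casanovas and Ziegler \cite{CZ}, which builds on \cite{BB}, stability of the expansion then reduces to stability of the structure induced on that set, and sparseness makes the induced structure almost trivial. Conant, d'Elb\'ee, Halevi, Jimenez and Rideau-Kikuchi \cite{CDHJR} showed that the sparse set can also carry an unrelated stable structure. This places one structure on a small part of another. For a fusion we need to place each of two structures inside the other. The structure induced on the sparse sets is then the whole expansion, and the reduction becomes circular. We show that the circle is harmless, provided that every element is sent to a point which is generic over that element and over all earlier choices.

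Applied to the integers, the construction also settles a point left open by Conant \cite{Co}. He calls $A\subseteq\Z$ \emph{sufficiently sparse} if for no $n$ does the set of sums of at most $n$ elements of $A\cup -A$ contain a non-trivial subgroup. This is the condition that the method of \cite{PS} needs. He also proves that if $A\subseteq\N$ and $(\Z,+,0,A)$ is stable, then all sumsets $A+\dots+A$ have upper Banach density zero. The gap between the two statements motivates a question on bounded formulas in \cite[Section 4]{Co}. Conant and Laskowski \cite{CL} later showed that formulas are always bounded once constants are named. This does not decide whether a stable subset of $\N$ must be sufficiently sparse.

\begin{thmIntro}\label{Integers}
If $A\subseteq\N$ and $(\Z,+,0,A)$ is superstable, then $A$ is sufficiently sparse. On the other hand, the set
\[
A=\{n!\mid n\ge1\}\cup\{n!+(-1)^n\lfloor n/2\rfloor\mid n\ge1\}
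\]
satisfies $A-A=\Z$, and $(\Z,+,0,A)$ is stable.
\end{thmIntro}

Two further ideas are borrowed. The closed sets of Section \ref{sec:inj} play the part of the self-sufficient sets of \cite{Hr}, with an ordering in place of a predimension. The model for the whole construction is the free pairing function on a pure set, which is known to be stable; see \cite{BP}.

\section{Sparse injections}\label{sec:inj}

In this section we prove that a stable structure can be embedded into a sparse part of itself without losing stability. We use only the basic properties of forking, for which we refer to \cite{Pi}.

\begin{theorem}\label{Injection}
Let $T$ be a complete stable theory, possibly many-sorted, and let $X$ and $Y$ be sorts with $Y$ infinite. Then some model $M$ of $T$ carries an injection $f\colon X(M)\to Y(M)$ such that $(M,f)$ is stable. If the language is countable, then $M$ can be any countable model of $T$.
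\end{theorem}

Let $\kappa=|T|$, and fix a model $M_0$ of size at most $\kappa$. For the last assertion of the theorem, $M_0$ is the given countable model. We add constants for the elements of $M_0$ and call the resulting language $L$. Every set of parameters is understood to contain $M_0$.

Fix a non-algebraic type $p\in S(M_0)$ in the sort $Y$. It is stationary and definable, and we write $d_y\varphi(\bar z)$ for the $p$-definition of a formula $\varphi(y,\bar z)$. An element is \emph{generic over $C$} if it realizes the non-forking extension of $p$ to $C$. Such an element does not belong to $C$. By symmetry of forking:
\begin{equation}\label{sym}
\begin{gathered}
\text{if $e$ is generic over $C$ and $e'$ is generic over $Ce$,}\\
\text{then $e$ is generic over $Ce'$.}
\end{gathered}
\end{equation}
Equivalently, the operators $d_y$ and $d_{y'}$ commute.

A formula $\theta(y,\bar z,\bar w)$ is \emph{thin in $y$} if $d_y\theta$ is inconsistent. Let $\Theta$ be a finite set of such formulas. A \emph{$\Theta$-chain for $\bar a$ over $C$} is a sequence $(\bar b_j,e_j)_{j<n}$ such that each $e_j$ is generic over $C\bar b_{\le j}e_{<j}$ and $\theta_j(e_j,\bar b_j,\bar a)$ holds for some $\theta_j\in\Theta$.

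\begin{lemma}\label{Chains}
The length of a $\Theta$-chain is bounded by a natural number that depends only on $\Theta$.
\end{lemma}
\begin{proof}
A chain over $C$ is a chain over $M_0$, and a subsequence of a chain is a chain. So if there were no bound, some $\theta\in\Theta$ would have $\{\theta\}$-chains over $M_0$ of every finite length. Being such a chain is a type-definable condition, so by compactness there is one of length $\kappa^+$, say for $\bar a$. Put $C_j=M_0\bar b_{\le j}e_{<j}$. Then $e_j$ is generic over $C_j$, but not over $C_j\bar a$ because $\theta$ is thin. Hence $\tp(\bar a/C_{j+1})$ forks over $C_j$ for all $j<\kappa^+$, contradicting local character.
\end{proof}

\begin{definition}\label{DefSparse}
Let $M\succeq M_0$ be enumerated without repetitions as $(m_\alpha)_{\alpha<\lambda}$, where $\lambda$ is an infinite cardinal. Let $u_\alpha,v_\alpha\in Y(M)$ for $\alpha<\lambda$, with the $u_\alpha$ pairwise distinct, and put
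\[
B_\alpha=\{m_\beta\mid\beta\le\alpha\}\cup\{u_\beta,v_\beta\mid\beta<\alpha\}.
\]
The index $\alpha$ is \emph{regular} for a formula $\varphi(y,\bar z)$ if
\begin{align*}
\varphi(u_\alpha,\bar b)&\leftrightarrow d_y\varphi(\bar b)&&\text{for all $\bar b$ in $B_\alpha$, and}\\
\varphi(v_\alpha,\bar b)&\leftrightarrow d_y\varphi(\bar b)&&\text{for all $\bar b$ in $B_\alpha\cup\{u_\alpha\}$.}
\end{align*}
The injection $f\colon X(M)\to Y(M)$ given by $f(m_\alpha)=u_\alpha$ is \emph{sparse} if one of the following holds.
\begin{enumerate}[(i)]
\item $M=M_0$, $\lambda=\omega$, and for each formula all but finitely many indices are regular.
\item Every index is regular for every formula.
\end{enumerate}
\end{definition}

The $v_\alpha$ do not appear in $f$. They provide a supply of generic elements that are unrelated to it.

\begin{lemma}\label{Exists}
Some model of $T$ carries a sparse injection. If $L$ is countable, then $M_0$ does.
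\end{lemma}
\begin{proof}
Suppose that $L$ is countable, and list its formulas. We choose $u_n$ and then $v_n$ so that $u_n$ differs from the earlier $u_k$ and $n$ is regular for the first $n$ formulas. Each choice has to satisfy only finitely many formulas of $p$, so it can be made in $M_0$.

In general $T$ is stable in $\lambda=(2^\kappa)^+$, so it has a saturated model $M\succeq M_0$ of this size. In $M$ choose $u_\alpha$ generic over $B_\alpha$, and $v_\alpha$ generic over $B_\alpha u_\alpha$.
\end{proof}

For the rest of the section $f$ is a sparse injection, and we work in a monster model $(N,f)$ of the theory of $(M,f)$. Parameter sets are small. Formulas, types and genericity refer to $L$ unless $f$ is mentioned.

\begin{definition}
A \emph{knot over $C$} is a non-empty finite set $S\subseteq X$ such that for no $x\in S$ is $f(x)$ generic over $C\cup S\cup f(S\setminus\{x\})$. We write $D(C)$ for the union of all knots over $C$. The set $C$ is \emph{closed} if it contains $D(C)$ and $f(D(C))$.
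\end{definition}

Three remarks will be used without comment. A knot over $C$ is a knot over every larger set. If $S$ is a knot over $C$ and $R\subsetneq S$, then $S\setminus R$ is a knot over $C\cup R\cup f(R)$. If $f(x)\in C$, then $\{x\}$ is a knot over $C$.

Knots are witnessed by formulas. Let $\bar x=(x_1,\dots,x_n)$ and $\bar y=(y_1,\dots,y_n)$. Call $\chi(\bar x,\bar y,\bar w)$ \emph{tight} if it implies that the $x_i$ are distinct and it is thin in each $y_i$. A \emph{$\chi$-knot over $\bar c$} is a tuple $\bar x$ such that $\chi(\bar x,f(\bar x),\bar c)$ holds. Its entries form a knot over $\bar c$. Conversely, let $\bar x$ enumerate a knot over $C$. There are $\bar c$ in $C$ and formulas $\theta_i$ such that $\theta_i\wedge\neg d_{y_i}\theta_i$ holds of $(\bar x,f(\bar x),\bar c)$ for each $i$. The conjunction of these formulas with the inequations $x_i\ne x_j$ is a tight formula $\chi$, and $\bar x$ is a $\chi$-knot over $\bar c$.

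The next lemma is the only place where sparseness is used.

\begin{lemma}\label{Axioms}
\
\begin{enumerate}[(a)]
\item The set $M_0$ is closed.
\item For every $C$ there is an element $e$, generic over $C$, with $D(Ce)=D(C)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\chi$ be tight, let $\bar x$ be a $\chi$-knot over $\bar c$ in $M$, and let $x_i=m_\beta$ be its entry of largest index. Suppose that $\bar c$ lies in $B_\beta$. Then all arguments of $\chi(\bar x,f(\bar x),\bar c)$, apart from $f(x_i)=u_\beta$, lie in $B_\beta$. Since $\chi$ is thin in $y_i$, we conclude:
\begin{equation}\label{last}
\text{$\beta$ is not regular for $\chi$, regarded as a formula in $y_i$.}
\end{equation}

(a) Take $\bar c$ empty. In case (ii) of Definition \ref{DefSparse} there are no $\chi$-knots in $M$, hence none in $N$, and $D(M_0)=\emptyset$. In case (i) there are only finitely many $\chi$-knots in $M=M_0$, so $N$ contains no others. As $f$ maps $X(M)$ into $M$, the set $M_0$ is closed.

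(b) Consider the conditions on $y$ which say that $y$ is generic over $C$, together with
\[
\forall\bar x\,\big(\chi(\bar x,f(\bar x),\bar c,y)\to d_y\chi(\bar x,f(\bar x),\bar c)\big)
\]
for all tight $\chi(\bar x,\bar y,\bar w,y)$ and all $\bar c$ in $C$. The formula $d_y\chi$ is again tight, because $d_y$ commutes with each $d_{y_i}$. So any realization $e$ of these conditions satisfies $D(Ce)=D(C)$.

Fix finitely many of the conditions. By elementarity it suffices to satisfy them in $M$, for an arbitrary value of $\bar c$ in $M$. Choose $\alpha$ such that $\bar c$ lies in $B_\alpha$ and every index $\beta\ge\alpha$ is regular for the formulas involved, regarded as formulas in $y$ or in any $y_i$. We claim that $v_\alpha$ works. It satisfies the genericity conditions by regularity. If $\bar x$ is a $\chi$-knot over $\bar cv_\alpha$, then by \eqref{last} none of its entries has index greater than $\alpha$. Hence $\bar x$ and $f(\bar x)$ lie in $B_\alpha\cup\{u_\alpha\}$, and regularity gives $d_y\chi(\bar x,f(\bar x),\bar c)$.
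\end{proof}

\begin{lemma}\label{Basic}
\
\begin{enumerate}[(a)]
\item The set $\cl(C):=C\cup D(C)\cup f(D(C))$ is closed, and $D(\cl(C))=D(C)$.
\item Every $S\subseteq X\setminus D(C)$ has a linear order such that, for each $x\in S$, the element $f(x)$ is generic over
\[
C\cup\{x'\in S\mid x'\le x\}\cup\{f(x')\mid x'\in S,\ x'<x\}.
\]
We call such an order \emph{good over $C$}.
\item Let $C$ be closed and let $x\in C\setminus D(C)$ be of sort $X$. Then $f(x)$ is generic over $C$, and $D(Cf(x))=D(C)\cup\{x\}$. In particular $Cf(x)$ is closed.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $S$ be a knot over $\cl(C)$. It is a knot over $C\cup S_0\cup f(S_0)$, where $S_0$ is a finite union of knots over $C$. Then $S\cup S_0$ is a knot over $C$, so $S\subseteq D(C)$.

(b) Suppose that $S$ is finite and non-empty. As it is not a knot, some $x\in S$ has $f(x)$ generic over $C\cup S\cup f(S\setminus\{x\})$. Put $x$ last, and order the rest by induction. The general case follows by compactness, since genericity has finite character and the restriction of a good order is good.

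(c) The first assertion holds because $\{x\}$ is not a knot over $C$. Clearly $x\in D(Cf(x))$. If $D(Cf(x))$ had a further element outside $D(C)$, there would be a knot $S$ over $Cf(x)$ disjoint from $D(C)\cup\{x\}$. Give $S\cup\{x\}$ a good order over $C$, let $x'$ be the largest element of $S$, and put $B=C\cup S\cup f(S\setminus\{x'\})$. If $x<x'$, then $f(x')$ is generic over $Bf(x)$. If $x>x'$, then $f(x')$ is generic over $B$ and $f(x)$ is generic over $Bf(x')$, so the same conclusion follows from \eqref{sym}. Thus $S$ is not a knot over $Cf(x)$, a contradiction.
\end{proof}

We now show that a finite tuple creates few new knots.

\begin{lemma}\label{Few}
If $C$ is closed and $\bar a$ is a finite tuple, then $D(C\bar a)\setminus D(C)$ has size at most $\kappa$.
\end{lemma}
\begin{proof}
Otherwise there are $\kappa^+$ many knots over $C\bar a$ whose parts outside $D(C)$ are distinct. By the $\Delta$-system lemma we may assume that these parts are $R\cup P_\alpha$, for $\alpha<\kappa^+$, where $R$ and the $P_\alpha$ are pairwise disjoint and the $P_\alpha$ are non-empty. Let $\bar a'$ list $\bar a$, $R$ and $f(R)$. Since $C$ is closed, each $P_\alpha$ is a knot over $C\bar a'$. There are only $\kappa$ formulas, so we may assume that for a single tight $\chi$ each $P_\alpha$ is enumerated by a $\chi$-knot over $\bar c_\alpha\bar a'$, with $\bar c_\alpha$ in $C$. Let $\Theta$ consist of $\chi$ with each of the variables $y_i$ singled out in turn.

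Take any $n$ of the sets $P_\alpha$. Give their union a good order over $C$, and list them in increasing order of their largest elements. For the $j$th set, let $e_j$ be the image under $f$ of its largest element. Let $\bar b_j$ consist of its tuple $\bar c_\alpha$, its elements, and the images of its other elements. Then $(\bar b_j,e_j)_{j<n}$ is a $\Theta$-chain for $\bar a'$ over $C$. As $n$ is arbitrary, this contradicts Lemma \ref{Chains}.
\end{proof}

\begin{corollary}\label{Finite}
For every tight $\chi$ and every $\bar c$ there are only finitely many $\chi$-knots over $\bar c$. Consequently $\cl(C)$ is small whenever $C$ is, and every elementary substructure of $(N,f)$ is closed.
\end{corollary}
\begin{proof}
By Lemmas \ref{Axioms}(a) and \ref{Few}, the set $D(M_0\bar c)$ has size at most $\kappa$. The $\chi$-knots over $\bar c$ therefore form a small definable set in $(N,f)$, and such a set is finite. So $D(C)$ is algebraic over $C$ in $(N,f)$, which gives the remaining assertions.
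\end{proof}

The following lemma is the main step. It takes the place of the smallness of the predicate in \cite{CZ,PS}. Since $T$ may have the finite cover property, we cannot expect to realize a non-forking extension over all the values of $f$ at once. Instead we remove unwanted knots one element at a time.

\begin{lemma}\label{Extension}
Let $C$ be closed and let $q(\bar w)$ be a complete type over $C$ in finitely many variables. Then $q$ has a realization $\bar a$ with $D(C\bar a)=D(C)$. In particular $C\bar a$ is closed.
\end{lemma}
\begin{proof}
Let $\Xi$ be a finite set of tight formulas $\chi(\bar x,\bar y,\bar w)$. A $\Xi$-knot is a $\chi$-knot for some $\chi\in\Xi$.

\medskip\noindent\textbf{Claim.} For every closed $C$ and every complete type $q(\bar w)$ over $C$, there is $\bar a\models q$ such that all $\Xi$-knots over $\bar a$ have their entries in $D(C)$.

\medskip
Let $\Theta$ consist of the formulas of $\Xi$ with each variable $y_i$ singled out in turn. Let $\rho(q)$ be the maximal length of a $\Theta$-chain over $C$ for a realization of $q$. It is finite by Lemma \ref{Chains}. We prove the claim by induction on $\rho(q)$, for all closed $C$ at once.

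For $\bar a\models q$, let $S(\bar a)$ be the set of entries of $\Xi$-knots over $\bar a$ which lie outside $D(C)$. It is finite by Corollary \ref{Finite}. Choose $\bar a$ with $|S(\bar a)|$ minimal, and suppose for a contradiction that $S(\bar a)\ne\emptyset$. Give $S^*=D(C\bar a)\setminus D(C)$ a good order over $C$, and let $x$ be the largest element of the subset $S(\bar a)$. Put
\[
C_1=C\cup\{x'\in S^*\mid x'\le x\}\cup\{f(x')\mid x'\in S^*,\ x'<x\}.
\]
Then $f(x)$ is generic over $C_1$.

We check that $C_1$ is closed. A knot over $C_1$ is a knot over $\cl(C\bar a)$, so it lies in $D(C)\cup S^*$ by Lemma \ref{Basic}(a). Suppose that its largest element $x''$ in $S^*$ satisfies $x''\ge x$. As the order is good, $f(x'')$ is then generic over $C_1$, the knot, and the images of its other elements. This is impossible. Hence
\[
D(C_1)=D(C)\cup\{x'\in S^*\mid x'<x\},
\]
and $C_1$ is closed.

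By Lemma \ref{Axioms}(b) there is $e$ generic over $C_1$ with $D(C_1e)=D(C_1)$, so $C_1e$ is closed as well. The map that fixes $C_1$ and sends $f(x)$ to $e$ is $L$-elementary. Let $q'$ be the image of $\tp(\bar a/C_1f(x))$ under this map.

The element $x$ occurs in a $\Xi$-knot over $\bar a$, and by the choice of $x$ the other entries of that knot lie in $D(C_1)$. So $q'$ contains a formula $\theta(e,\bar b,\bar w)$ with $\theta\in\Theta$ and $\bar b$ in $C_1$. Putting $(\bar b,e)$ in front of a chain over $C_1e$ for a realization of $q'$ gives a chain over $C$. Thus $\rho(q')<\rho(q)$.

By induction there is $\bar a'\models q'$ all of whose $\Xi$-knots have their entries in $D(C_1)$. These entries and their images lie in $C_1$, and $\bar a'$ has the same type as $\bar a$ over $C_1$. So every $\Xi$-knot over $\bar a'$ is a $\Xi$-knot over $\bar a$. As $x\notin D(C_1)$, we get $S(\bar a')\subseteq S(\bar a)\setminus\{x\}$. This contradicts minimality and proves the claim.

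\medskip
Now let $\chi$ be tight and let $\bar c$ be a tuple in $C$. Let $Z_{\chi,\bar c}$ be the set of tuples $\bar x$ from $D(C)$ such that $\chi(\bar x,f(\bar x),\bar c,\bar w)\in q$. It is finite by Corollary \ref{Finite}. So the condition ``every $\chi$-knot over $\bar c\bar w$ belongs to $Z_{\chi,\bar c}$'' is first-order over $C$ in $(N,f)$. Any finitely many of these conditions are consistent with $q$: apply the claim to the type of $\bar c\bar w$ over $C$, where $\bar c$ lists all parameters involved. By saturation some $\bar a\models q$ satisfies all of them, and then $D(C\bar a)=D(C)$.
\end{proof}

We can now describe the types of the expansion.

\begin{proposition}\label{Types}
Let $\sigma\colon C\to C'$ be an $L$-elementary bijection between closed sets. Suppose that $\sigma(D(C))=D(C')$ and that $\sigma$ commutes with $f$ on $D(C)$. Then $\sigma$ is elementary in $(N,f)$.
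\end{proposition}
\begin{proof}
Such maps preserve the graph of $f$, since $f(x)\in C$ implies $x\in D(C)$. So it is enough to show that they form a back-and-forth system. By symmetry, given $a\in N$ we need only extend $\sigma$ to a map of the same kind defined on $E=\cl(Ca)$. We look for a map $\tau\supseteq\sigma$ on $E$ such that:
\begin{enumerate}
\item $\tau$ is $L$-elementary;
\item $f(\tau(x))=\tau(f(x))$ for all $x\in D(E)$;
\item for every tight $\chi$ and every $\bar c$ in $E$, each $\chi$-knot over $\tau(\bar c)$ is the image of one of the finitely many $\chi$-knots over $\bar c$.
\end{enumerate}
These conditions imply that $D(\tau(E))=\tau(D(E))$ and that $\tau(E)$ is closed. They are expressed by a small set of formulas of $(N,f)$, so it suffices to satisfy finitely many of them.

Fix such a finite set. Let $x_1<\dots<x_n$ be the elements of $D(E)\setminus D(C)$ that occur in the chosen instances of (2), or in a knot mentioned in the chosen instances of (3), listed in a good order over $C$. Put $C_j=C\cup\{x_i,f(x_i)\mid i\le j\}$. We construct $L$-elementary maps $\sigma_j\colon C_j\to C_j'$, starting from $\sigma_0=\sigma$, such that $C_j'$ is closed,
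\[
D(C_j')=\sigma_j\big(D(C)\cup\{x_1,\dots,x_j\}\big),
\]
and $\sigma_j$ commutes with $f$ on $D(C)\cup\{x_1,\dots,x_j\}$.

Given $\sigma_j$, use Lemma \ref{Extension} to choose a realization $x'$ of $\sigma_j(\tp(x_{j+1}/C_j))$ with $D(C_j'x')=D(C_j')$. Then $x'\notin D(C'_j)$, because $x_{j+1}\notin D(C)\cup\{x_1,\dots,x_j\}$. By Lemma \ref{Basic}(c), $f(x')$ is generic over $C_j'x'$. Since the order is good, $f(x_{j+1})$ is generic over $C_jx_{j+1}$. So we may send $x_{j+1}$ to $x'$ and $f(x_{j+1})$ to $f(x')$. Lemma \ref{Basic}(c) shows that this map $\sigma_{j+1}$ has the required properties.

Finally, use Lemma \ref{Extension} once more to extend $\sigma_n$ to the finitely many remaining elements mentioned in our conditions, without creating new knots. The resulting map $\tau$ satisfies the chosen instances of (1) and (2). In a chosen instance of (3), a $\chi$-knot over $\tau(\bar c)$ has its entries in $D(C_n')$. It is therefore the image of a tuple on which $\tau$ commutes with $f$. As $\tau$ is $L$-elementary, that tuple is a $\chi$-knot over $\bar c$.
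\end{proof}

\begin{proposition}\label{Stable}
If $f$ is a sparse injection, then $(M,f)$ is stable.
\end{proposition}
\begin{proof}
Let $\mu$ be an infinite cardinal with $\mu^\kappa=\mu$, and let $K$ be an elementary substructure of $(N,f)$ of size $\mu$. It is closed by Corollary \ref{Finite}. For $a\in N$ let $\bar x_a$ enumerate $D(Ka)\setminus D(K)$. By Lemma \ref{Few} this tuple has length at most $\kappa$, and
\[
\cl(Ka)=K\cup\{a\}\cup\bar x_a\cup f(\bar x_a).
\]
By Proposition \ref{Types}, the $L$-type of $(a,\bar x_a,f(\bar x_a))$ over $K$ determines the type of $a$ over $K$ in $(N,f)$. Since $T$ is stable, there are at most $\mu^\kappa=\mu$ such $L$-types. Hence the theory of $(M,f)$ is $\mu$-stable.
\end{proof}

Theorem \ref{Injection} follows from Lemma \ref{Exists} and Proposition \ref{Stable}, after forgetting the constants.

\section{Fusions of stable theories}

It remains to turn injections into bijections. The Schr\"oder--Bernstein argument is not first-order, but Hilbert's hotel is, once a successor function is available. Let $\Omega$ denote a sort carrying the strongly minimal theory of $(\N,0,s)$. In every model, $s$ is a bijection from $\Omega$ onto $\Omega\setminus\{0\}$.

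\begin{lemma}\label{Bijection}
Let $T$ be a complete stable theory with a sort $\Omega$ as above, and let $P$ and $Q$ be infinite sorts. Then $T$ has a complete stable extension, in a language with two new function symbols, in which there is an $\emptyset$-definable bijection from $P$ to $Q$. If the language is countable, any given countable model of $T$ can be expanded in this way.
\end{lemma}
\begin{proof}
Products of sorts may be treated as sorts. Applying Theorem \ref{Injection} twice, we add injections $g\colon P\times\Omega\to Q$ and $h\colon Q\times\Omega\to P$. Define a map from the disjoint union $P\sqcup Q$ to $Q$ as follows. Send $x\in P$ to $g(x,0)$, send $g(x,n)$ to $g(x,s(n))$, and fix the remaining elements of $Q$. This is a bijection. In the same way $h$ gives a bijection from $P\sqcup Q$ to $P$. Composing one with the inverse of the other proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
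Take a model $M_i$ of each $T_i$. Form the many-sorted structure with one sort $P_i$ for each $M_i$, one further sort $(\N,0,s)$, and no relations between different sorts. Each of its formulas is equivalent to a boolean combination of formulas from single sorts, so its theory is stable.

Well-order $J$, with least element $0$. Using Lemma \ref{Bijection} at successor steps and taking unions at limits, we build an increasing chain of complete stable theories in which each $P_i$ in turn acquires an $\emptyset$-definable bijection with $P_0$. The union of such a chain is stable, since a formula with the order property would already have it in some member of the chain. In a model of the final theory, transport the $L_i$-structure of each $P_i$ to $P_0$. The resulting structure on $P_0$ is definable in a stable structure, so it is stable, and it is a model of every $T_i$.

In the countable case, order $J$ in type at most $\omega$ and start from the given models. The language is countable at each step, so each step can be carried out by expanding the same countable structure. The reduct of $P_0$ to $L_i$ is then isomorphic to $M_i$.
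\end{proof}

The same argument applies to imaginary sorts.

\begin{corollary}
Every countably infinite stable structure $M$ in a countable language has a stable expansion, in a countable language, which eliminates imaginaries and defines a bijection from $M^2$ to $M$.
\end{corollary}
\begin{proof}
Adjoin the sort $\Omega$, apply Lemma \ref{Bijection} to $M^2$ and $M$, and keep only $M$ with the resulting bijection. Next, use Theorem \ref{Injection} to add an injection into $M$ from each of the countably many imaginary sorts of this structure, one at a time. Repeat the last step $\omega$ times.
\end{proof}

The obstruction to superstability comes from the following result of Berline and Lascar \cite{BL}. Recall that the Lascar rank of a definable set is the supremum of the ranks of the types in it, and that in a superstable group it is attained exactly by the generic types.

\begin{fact}\label{Monomial}
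An infinite field definable in a superstable theory has Lascar rank $\omega^\alpha\cdot n$, for some ordinal $\alpha$ and some integer $n\ge1$.
\end{fact}

\begin{proof}[Proof of Theorem \ref{NoSuper}]
Let $K$ be a differentially closed field of characteristic zero and let $k$ be its field of constants. Let $T_1$ be the theory of the set $K\times k$ with all the relations that are $\emptyset$-definable in $K$. It is $\omega$-stable, and both fields can be recovered in it as the subsets $K\times\{0\}$ and $\{0\}\times k$. Let $T_2$ be the theory of algebraically closed fields of characteristic zero.

Suppose that $T_1\cup T_2$ has a superstable completion, and compute ranks there. By Fact \ref{Monomial} we have $\U(K)=\omega^\alpha\cdot n$ and $\U(k)=\omega^\beta\cdot m$. The field $K$ has infinite dimension over $k$, so $k^j$ embeds definably in $K$ for every $j$. Hence $\U(K)\ge\omega^\beta\cdot mj$ for every $j$, and so $\alpha>\beta$. A generic element of the group $K\times k$ is an independent pair of generics. The universe therefore has rank $\omega^\alpha\cdot n+\omega^\beta\cdot m$. But $T_2$ makes the universe a field, which contradicts Fact \ref{Monomial}.
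\end{proof}

\section{Expansions of $(\Z,+,0)$}

By Theorem \ref{Main}, any countably infinite stable structure in a countable language can be given the universe $\Z$ so that it remains stable together with addition. For instance, $(\Z,+,0)$ has a stable expansion in which $\Z$ itself is an algebraically closed field. In this last section we prove Theorem \ref{Integers}, beginning with the example. For the integers a sparse injection can be written down, and its image is the set of factorials studied in \cite{PS}.

\begin{proposition}\label{Factorials}
For $n\ge1$ put $m_n=(-1)^n\lfloor n/2\rfloor$, so that $(m_n)_{n\ge 1}$ enumerates $\Z$. Define $f(m_n)=n!$. Then $(\Z,+,0,f)$ is stable.
\end{proposition}
\begin{proof}
Let $M_0=(\Z,+,0)$, and let $p$ be the non-algebraic type over $\Z$ of an element divisible by every positive integer. Put $u_n=n!$ and $v_n=n!\lfloor\sqrt n\rfloor$. By Proposition \ref{Stable} it suffices to check condition (i) of Definition \ref{DefSparse}.

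By quantifier elimination, a formula $\varphi(y,\bar z)$ is a boolean combination of formulas in $\bar z$ alone, equations $ky=t(\bar z)$ with $k\neq0$, and congruences $ky\equiv t(\bar z)\pmod l$. Here $t$ is an affine form with integer coefficients. For large $n$ both $u_n$ and $v_n$ are divisible by $l$, so they satisfy the same congruences as $p$. Moreover, for large $n$ the elements of $B_n$ have absolute value at most $v_{n-1}$, while $u_n/v_{n-1}$ and $v_n/u_n$ tend to infinity. So for large $n$ the equations fail for $u_n$ over $B_n$, and for $v_n$ over $B_n\cup\{u_n\}$. Hence all large $n$ are regular for $\varphi$.
\end{proof}

For the superstable case we need a lemma of Ziegler \cite{Zi2}.

\begin{fact}\label{Stabilizer}
Let $a$ and $b$ be elements of a stable abelian group such that $a$, $b$ and $a+b$ are pairwise independent over a model $B$. Then $\tp(a/B)$ and $\tp(b/B)$ have the same stabilizer $H$, and each of them is a generic type of a coset of $H$.
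\end{fact}

The proof below shares its main observation with the proof of \cite[Theorem 1]{PS}: a non-trivial subgroup that is definable over the standard model has finite index. We write $A^{(m)}$ for the $m$-fold sumset $A+\dots+A$.

\begin{proposition}\label{Super}
If $A\subseteq\N$ and $(\Z,+,0,A)$ is superstable, then $A$ is sufficiently sparse.
\end{proposition}
\begin{proof}
Suppose not, and work in a monster model $G$. Let $\alpha$ be such that $\omega^\alpha\le\U(G)<\omega^{\alpha+1}$. Some generic element of $G$ over $\Z$ is a finite sum of elements of $A\cup-A$. By the Lascar inequalities, some type containing $x\in A$ has rank at least $\omega^\alpha$.

Let $l\ge1$ be maximal such that, for some $m$, a type containing $x\in A^{(m)}$ has rank at least $\omega^\alpha\cdot l$. Passing to an extension, we find such a type $r$, over a model, of rank exactly $\omega^\alpha\cdot l$. Let $r'$ be a conjugate of $r$ over $\Z$. Let $a$ and $b$ be independent realizations of the non-forking extensions of $r$ and $r'$ to a common model $B$. Since $a+b\in A^{(2m)}$, we have $\U(a+b/B)<\omega^\alpha\cdot(l+1)$. On the other hand,
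\[
\omega^\alpha\cdot2l=\U(a,b/B)\le\U(a/B,a+b)\oplus\U(a+b/B).
\]
Hence $\U(a/B,a+b)=\omega^\alpha\cdot l$, so $a$ is independent from $a+b$ over $B$. The same holds for $b$. By Fact \ref{Stabilizer}, the types $r$ and $r'$ have the same stabilizer $H$, and $r$ is a generic type of a coset of $H$.

As $r'$ was arbitrary, the infinite type-definable group $H$ is invariant over $\Z$. By stability it is an intersection of subgroups definable over $\Z$. Each of these meets $\Z$ non-trivially, and so has finite index. Thus $r$ is a generic type of $G$. It follows that finitely many translates of $A^{(m)}$ cover $G$, and by elementarity finitely many translates of $A^{(m)}$ cover $\Z$. This is impossible, since $A^{(m)}\subseteq\N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Integers}]
The first assertion is Proposition \ref{Super}. For the second, let $f$ be as in Proposition \ref{Factorials}. Then
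\[
A=\{f(x)\mid x\in\Z\}\cup\{f(x)+x\mid x\in\Z\}.
\]
So $A$ is definable in $(\Z,+,0,f)$, and $(\Z,+,0,A)$ is stable. Every integer $x$ is the difference of the elements $f(x)+x$ and $f(x)$ of $A$.
\end{proof}

We end with three problems that our results leave open.

\begin{question}
\
\begin{itemize}
\item Which pairs of superstable theories have a superstable fusion?
\item Can any two stable structures of the same uncountable cardinality be placed on a common universe so that the result is stable?
\item Do any two connected stable expansions of an infinite vector space over a finite field have a stable fusion over that vector space?
\end{itemize}
\end{question}

\begin{thebibliography}{99}

\bibitem{BB} J. Baldwin and M. Benedikt, Stability theory, permutations of indiscernibles, and embedded finite models, \emph{Trans. Amer. Math. Soc.} 352 (2000), 4937--4969.

\bibitem{BMZ} A. Baudisch, A. Martin-Pizarro and M. Ziegler, Fusion over a vector space, \emph{J. Math. Log.} 6 (2006), 141--162.

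\bibitem{BL} C. Berline and D. Lascar, Superstable groups, \emph{Ann. Pure Appl. Logic} 30 (1986), 1--43.

\bibitem{BP} E. Bouscaren and B. Poizat, Des belles paires aux beaux uples, \emph{J. Symbolic Logic} 53 (1988), 434--442.

\bibitem{CZ} E. Casanovas and M. Ziegler, Stable theories with a new predicate, \emph{J. Symbolic Logic} 66 (2001), 1127--1140.

\bibitem{Co} G. Conant, Stability and sparsity in sets of natural numbers, \emph{Israel J. Math.} 230 (2019), 471--508; arXiv:1701.01387.

\bibitem{CDHJR} G. Conant, C. d'Elb\'ee, Y. Halevi, L. Jimenez and S. Rideau-Kikuchi, Enriching a predicate and tame expansions of the integers, arXiv:2203.07226.

\bibitem{CL} G. Conant and M. C. Laskowski, Weakly minimal groups with a new predicate, \emph{J. Math. Log.} 20 (2020), 2050011.

\bibitem{Hr} E. Hrushovski, Strongly minimal expansions of algebraically closed fields, \emph{Israel J. Math.} 79 (1992), 129--151.

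\bibitem{KTW1} A. Kruckman, M. C. Tran and E. Walsberg, Interpolative fusions I, arXiv:1811.06108.

\bibitem{KTW2} A. Kruckman, M. C. Tran and E. Walsberg, Interpolative fusions II: preservation results, arXiv:2201.03534.

\bibitem{PS} D. Palac\'in and R. Sklinos, On superstable expansions of free abelian groups, \emph{Notre Dame J. Form. Log.} 59 (2018), 157--169.

\bibitem{Pi} A. Pillay, \emph{Geometric Stability Theory}, Oxford University Press, 1996.

\bibitem{PT} A. Pillay and A. Tsuboi, Amalgamations preserving $\aleph_0$-categoricity, \emph{J. Symbolic Logic} 62 (1997), 1070--1074.

\bibitem{Po} B. Poizat, Superg\'en\'erix, \emph{J. Algebra} 404 (2014), 240--270.

\bibitem{Ts} A. Tsuboi, Random amalgamation of simple theories, \emph{Math. Log. Q.} 47 (2001), 45--50.

\bibitem{Zi} M. Ziegler, Fusion of structures of finite Morley rank, in \emph{Model Theory with Applications to Algebra and Analysis}, vol. 1, London Math. Soc. Lecture Note Ser. 349, Cambridge University Press, 2008, 225--248.

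\bibitem{Zi2} M. Ziegler, A note on generic types, arXiv:math/0608433.

\end{thebibliography}

\end{document}
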